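\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hyp}{Hypothesis (H)}
\numberwithin{equation}{section}

\begin{document}

\title{On parabolic equations with a rough time-dependent density}
\author{Claude}
\date{Autonomous unpublished manuscript}
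\maketitle

\begin{abstract}
We determine how much regularity in time the equation $\rho(t,x)\partial_tu=\dv(a(t,x)\nabla u)$ needs for the H\"older estimate and the Harnack inequality, when no regularity in space is assumed. First, we prove both estimates for an arbitrary density $\rho$ and a matrix $a$ independent of time. Then we show that, if $\rho$ and $a$ are H\"older continuous in time with exponents $\alpha,\beta\in[0,1]$, the estimates hold if and only if $\alpha+\beta>\frac12$. For $\alpha>0$, the same condition characterizes two-sided Gaussian bounds. Finally, we find the exact moduli of continuity when only one coefficient is constrained, and for the heat equation of an evolving Riemannian metric, where the critical exponent is $\frac14$.
\end{abstract}

\section{Introduction}

Parabolic equations of mixed divergence and nondivergence type were examined by Chen and Safonov in \cite{CS}. They have the form
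\begin{equation}\label{eq}
\rho(t,x)\,\partial_tu=\dv\big(a(t,x)\nabla u\big),\qquad (t,x)\in\R\times\R^d,
\end{equation}
where the density $\rho$ and the symmetric matrix $a$ are bounded above and below by positive constants. If $\rho=1$, the theory of Nash \cite{Nash}, Moser \cite{Moser} and Aronson \cite{Aronson} gives a H\"older estimate, a Harnack inequality and Gaussian bounds, with constants independent of the smoothness of $a$. This remains true if $\rho$ depends on $t$ alone or on $x$ alone (see \cite{PE,Sturm}). If $a$ is the identity, the first two estimates follow from the theorem of Krylov and Safonov \cite{KS}. However, Chen and Safonov proved that both fail for general coefficients, already when $d=1$.

This raises the question of how much regularity in time restores the theory. The question appears whenever the reference measure of a diffusion moves. For instance, the heat equation $\partial_tu=\Delta_{g(t)}u$ is \eqref{eq} with
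\begin{equation}\label{metric}
\rho=\sqrt{\det g},\qquad a=\sqrt{\det g}\;g^{-1}.
\end{equation}
The energy method produces the term $\iint u^2\,\partial_t\rho$. The positive results known to us control it by a bound on $\partial_t\rho$ or by its sign. Kopfer and Sturm \cite{KoSt} work with metrics and measures that are Lipschitz in time; see also Paronetto \cite{Par}. For random walks among time-dependent conductances, Huang and Kumagai \cite{HK} showed that Gaussian bounds can fail. Dembo, Huang and Zheng \cite{DHZ} proved such bounds under monotonicity or bounded variation assumptions, and asked for a sharp threshold in their model.

Our aim is to find the threshold for \eqref{eq}. The following example shows where it should be. Let $d=1$, $\xi=kx+k^2t$, $\ep=\frac14k^{-2\alpha}$ and $\delta=\frac14k^{-2\beta}$, and define
\[
\rho=1+\ep\cos\xi,\qquad
a=\frac{1-\delta(1-\frac12\ep^2)\sin\xi-\frac14\ep\delta\sin2\xi}{1-\delta\cos\xi}.
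\]
These coefficients are H\"older continuous in time with exponents $\alpha$ and $\beta$, uniformly in $k\geq1$. A direct computation shows that
\[
u(t,x)=x+\tfrac12\ep\delta k\,t-\tfrac{\delta}{k}\sin\xi
\]
solves \eqref{eq}. Thus the two oscillations combine into a drift of order $k^{1-2\alpha-2\beta}$.

We prove that the H\"older estimate and the Harnack inequality hold exactly when
\begin{equation}\label{young}
\alpha+\beta>\tfrac12 .
\end{equation}
Here an exponent $0$ means that the coefficient is unconstrained, and nothing is required in the space variable. In particular, the estimates hold for
\begin{equation}\label{aut}
\rho(t,x)\,\partial_tu=\dv\big(a(x)\nabla u\big)
\end{equation}
with constants depending only on the dimension and the ellipticity. This case is covered by neither of the two classical theories. As in \cite{CS}, all our statements are a priori estimates: the coefficients are smooth, but the constants do not depend on their smoothness.

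The exponent $\frac12$ is familiar from Lions' problem of maximal $L^2$-regularity (see \cite{AO,AE,DZ,Fackler}), and measurable factors like $\rho$ are allowed in that theory by Arendt, Dier, Laasri and Ouhabaz \cite{ADLO}. Those results are Hilbert space estimates, while ours are pointwise. From that literature we use Kaplan's hidden coercivity \cite{Kaplan}, and the idea of Dier and Zacher \cite{DZ} of shifting the energy space by a fractional time derivative.

Section \ref{s2} collects the definitions and the classical facts. In Section \ref{s3} we prove the H\"older estimate for \eqref{aut}. The main step is a substitute for the Aleksandrov maximum principle, which is not available for this equation.

In Section \ref{s4} we freeze the coefficients in time. We obtain the H\"older estimate and the Harnack inequality under an integral form of \eqref{young} (Theorem \ref{main}). In Section \ref{s5} we prove two-sided Gaussian bounds when $\rho$ has some positive regularity (Theorem \ref{gauss}).

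In Section \ref{s6} we show that these conditions are sharp (Theorem \ref{sharp}). If a modulus of continuity $\omega$ in time is imposed on only one of $\rho$ and $a$, the necessary and sufficient condition is $\int_0^1\omega(h)^2h^{-2}dh<\infty$. If it is imposed on the metric $g$ in \eqref{metric}, the condition is $\int_0^1\omega(h)^2h^{-3/2}dh<\infty$. Hence a metric needs to be H\"older continuous in time of any order above $\frac14$, and the order $\frac14$ is not enough.

\section{Preliminaries}\label{s2}

Fix $d\geq1$ and $\lambda\in(0,1)$. A pair $(\rho,a)$ on $\R^{1+d}$ is called \emph{admissible} if it is smooth with bounded derivatives of all orders, $a$ is symmetric, and
\[
\lambda\leq\rho\leq\lambda^{-1},\qquad \lambda I\leq a\leq\lambda^{-1}I .
\]
We write $\cP=\rho\,\partial_t-\dv(a\nabla)$ and $Q_r(t,x)=(t-r^2,t]\times B_r(x)$. Solutions in a cylinder are assumed to be continuous on its closure.

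Since the coefficients are smooth, the comparison principle holds and $\cP$ has a positive fundamental solution $\Gamma(t,x;s,y)$ (see \cite{Friedman}). In the variables $(s,y)$, it solves the adjoint equation
\begin{equation}\label{adj}
\partial_s(\rho m)+\dv(a\nabla m)=0 .
\end{equation}
The measures $\mu^s_{t,x}(dy)=\Gamma(t,x;s,y)\rho(s,y)dy$ are probabilities and satisfy the Chapman--Kolmogorov equation. Every solution of at most linear growth satisfies $u(t,x)=\int u(s,y)\mu^s_{t,x}(dy)$. On the strip $\Sigma=(-5,5)\times\R^d$ we define
\[
\cG f(t,x)=\int_{-5}^t\int_{\R^d}\Gamma(t,x;s,y)f(s,y)\,dyds .
\]
Then $\cP\cG f=f$, and
\begin{equation}\label{triv}
\cG\rho=t+5,\qquad |\cG f(t,x)|\leq\lambda^{-1}\int_{-5}^t\|f(s)\|_\infty ds .
\end{equation}

\begin{definition}
A class of admissible pairs has property \textup{(P1)}, \textup{(P2)} or \textup{(P3)} if the corresponding statement holds with the same constants $C,\gamma>0$ for all its members.
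\begin{enumerate}
\item[\textup{(P1)}] If $0<r\leq R\leq1$ and $u$ solves \eqref{eq} in $Q_R(z)$, then
\[
\osc_{Q_r(z)}u\leq C(r/R)^\gamma\osc_{Q_R(z)}u .
\]
\item[\textup{(P2)}] If $R\leq1$ and $u\geq0$ solves \eqref{eq} in $Q_{4R}(t,x)$, then
\[
\sup_{Q_R(t-2R^2,x)}u\leq C\inf_{Q_R(t,x)}u .
\]
\item[\textup{(P3)}] If $0<\tau=t-s\leq1$ and $x,y\in\R^d$, then
\[
C^{-1}\tau^{-d/2}e^{-C|x-y|^2/\tau}\leq\Gamma(t,x;s,y)\leq C\tau^{-d/2}e^{-|x-y|^2/(C\tau)} .
\]
\end{enumerate}
\end{definition}

We take the following two results from the classical theory.

\begin{theorem}[Porper and Eidel'man \cite{PE}; see also Sturm \cite{Sturm}]\label{classic}
The class of admissible pairs with $\rho$ independent of $t$ has properties \textup{(P1)--(P3)}. By scaling, they hold for all $R$ and $\tau$.
\end{theorem}

\begin{lemma}[Aronson \cite{Aronson}; Section 5 of Fabes and Stroock \cite{FS}]\label{dir}
Let $a$ be independent of $t$, and let $S^R_t$ be the semigroup of $L=\dv(a\nabla)$ on $B_R$ with Dirichlet conditions. Then $\|S^R_t\|_{L^2\to L^\infty}\leq C(d,\lambda)t^{-d/4}$. For $0<t_1\leq t\leq t_2$, the kernel of $S^R_t$ is at least $c(d,\lambda,R,t_1,t_2)>0$ on $B_{R/2}\times B_{R/2}$.
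\end{lemma}

The next lemma is a device from \cite{KS}.

\begin{lemma}\label{pick}
Assume \textup{(P1)}. Let $N\geq1$, $\eta\in(0,1)$ and $R\leq2$, and let $u$ solve \eqref{eq} in $Q_R(z)$. Then there is a cylinder $Q_r(z')\subset Q_R(z)$ with $r\leq\eta R$ on which
\[
|u|\geq c\,(R/r)^N\sup_{Q_{R/2}(z)}|u| ,
\]
where $c>0$ depends on $N$, $\eta$ and the constants in \textup{(P1)}. In particular,
\begin{equation}\label{locbd}
\sup_{Q_{R/2}(z)}|u|\leq CR^{-(d+2)/2}\|u\|_{L^2(Q_R(z))}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D(z')$ be the largest radius of a cylinder with vertex $z'$ contained in $Q_R(z)$. Then $D\geq R/2$ on $Q_{R/2}(z)$. Choose $z'$ maximizing $D^N|u|$; we may assume that the maximum is positive. On $Q_{D(z')/2}(z')$ we have $D\geq D(z')/2$, and therefore $|u|\leq2^N|u(z')|$. By (P1), $|u|\geq\frac12|u(z')|$ on $Q_r(z')$ with $r=\kappa D(z')$, for a small constant $\kappa\leq\eta$. This is the first claim. The choice $N=(d+2)/2$ gives \eqref{locbd}.
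\end{proof}

We now introduce the measure of regularity in time. For a bounded function $f$ and $0<s<1$, let
\[
\omega_f(h)=\sup_{x}\sup_{|t-t'|\leq h}|f(t,x)-f(t',x)|,\qquad
[f]_s=\Big(\int_0^\infty\frac{\omega_f(h)^2}{h^{1+2s}}\,dh\Big)^{1/2}.
\]
We put $[f]_0=0$, and $\|f\|_{(s)}=\|f\|_\infty+[f]_s$ for $0\leq s<1$. Since $\omega_f$ is nondecreasing,
\begin{equation}\label{om}
\omega_f(h)\leq\sqrt{2s}\,h^s[f]_s,\qquad 0<s<1 .
\end{equation}
Let $\Lambda$ be the Fourier multiplier $1+|\tau|$, where $\tau$ is dual to $t$, and let $\|g\|_s=\|\Lambda^sg\|_{L^2}$. We denote by $E_s$ the real Hilbert space with norm
\[
\|u\|_{E_s}^2=\|u\|_{s+1/2}^2+\|\nabla u\|_s^2 .
\]
These norms, and the next lemma, will be used both on $\R^{1+d}$ and on a torus.

\begin{lemma}\label{mult}
For $0\leq s<1$ we have $\|fg\|_{\pm s}\leq C_s\|f\|_{(s)}\|g\|_{\pm s}$.
\end{lemma}

\begin{proof}
Let $s>0$ and $\delta_hg=g(\cdot+h,\cdot)-g$. By Plancherel's theorem, $\|g\|_s^2$ is comparable to $\|g\|_{L^2}^2+\int_0^\infty\|\delta_hg\|_{L^2}^2h^{-1-2s}dh$. It remains to note that $|\delta_h(fg)|\leq\|f\|_\infty|\delta_hg|+\omega_f(h)|g|$. The index $-s$ follows by duality, and the case $s=0$ is trivial.
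\end{proof}

\section{Time-independent diffusion matrices}\label{s3}

In this section $a$ does not depend on $t$, and $\rho$ is arbitrary. Constants depend on $d$, $\lambda$ and the radii involved. We use the notation of Lemma \ref{dir}.

\begin{theorem}\label{ks}
The class of admissible pairs with $a$ independent of $t$ has property \textup{(P1)}.
\end{theorem}

The proof rests on two facts. The first is the $L^2$ bound obtained by testing with $\partial_tu$, which also underlies the duality estimate of Pierre and Schmitt \cite{PS}. The second is that, for functions monotone in time, $\cP$ can be compared with operators of constant density. For $a=I$, monotone solutions were studied by Bouton, Desvillettes and Dietert \cite{BDD}. Here only the barriers are monotone.

\begin{lemma}\label{abp}
Let $0\leq f\leq1$, and let $v$ solve $\cP v=f$ in $(0,1)\times B_{1/2}$ with zero data on the parabolic boundary. Then $v\leq C\|f\|_{L^2}^{4/(d+6)}$.
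\end{lemma}

\begin{proof}
Multiply the equation by $\partial_tv$. Since $a$ is symmetric and independent of $t$, we get $\lambda\|\partial_tv\|_{L^2}\leq\|f\|_{L^2}$. Hence $\|Lv\|_{L^2}\leq C\|f\|_{L^2}$.

Fix $t\leq1$ and $\tau>0$. If $t\leq2\tau$, then $v(t)\leq2\tau/\lambda$ by comparison. Otherwise, choose $s\in(t-2\tau,t-\tau)$ such that $g=|Lv(s)|$ satisfies $\|g\|_{L^2}\leq C\tau^{-1/2}\|f\|_{L^2}$. Let $w$ solve $-Lw=g$ in $B_{1/2}$ with zero boundary values. Then $w\geq v(s)$ and $\|w\|_{L^2}\leq C\|g\|_{L^2}$.

For $r\geq s$, put $W(r)=S^{1/2}_{\lambda(r-s)}w$. We have $LW=-S^{1/2}_{\lambda(r-s)}g\leq0$, and so
\[
\cP W=(\lambda\rho-1)LW\geq0 .
\]
By comparison, $v(r)\leq W(r)+(r-s)/\lambda$. Thus, by Lemma \ref{dir}, in both cases
\[
v(t)\leq C\tau^{-(d+2)/4}\|f\|_{L^2}+2\tau/\lambda .
\]
Take $\tau=\|f\|_{L^2}^{4/(d+6)}$.
\end{proof}

Our lower barrier is $h_R(t)=S^R_{t/\lambda}1$. It takes values in $[0,1]$ and is nonincreasing in $t$. Therefore, by Lemma \ref{dir},
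\begin{equation}\label{bar}
\cP h_R=(\rho-\lambda)\partial_th_R\leq0,\qquad h_R\geq c(R,T)>0\ \text{ on }[0,T]\times B_{R/2}.
\end{equation}

\begin{lemma}\label{dens}
There are $\ep_0,c\in(0,1)$ with the following property. If $u\geq0$ solves \eqref{eq} in $(0,1)\times B_{1/2}$ and $|\{u<1\}|\leq\ep_0$, then $u(\frac12,\cdot)\geq c$ on $B_{1/4}$.
\end{lemma}

\begin{proof}
The function $w=t(h_{1/2}-u)$ is nonpositive on the parabolic boundary, and $\cP w\leq\rho(1-u)\leq\lambda^{-1}\one_{\{u<1\}}$. By Lemma \ref{abp}, $w\leq C\ep_0^{2/(d+6)}$. The claim follows from \eqref{bar}.
\end{proof}

\begin{lemma}\label{spread}
Let $R\geq2$ and $R^{-1}\leq T\leq R$. If $u\geq0$ solves \eqref{eq} in $(0,T]\times B_{2R}$ and $u(0,\cdot)\geq1$ on $B_{1/R}$, then $u(T,\cdot)\geq c(R)>0$ on $B_R$.
\end{lemma}

\begin{proof}
Let $B'=B_{1/(2R)}$. By \eqref{bar}, $u\geq h_{1/R}\geq c$ on $[0,T]\times B'$. Define
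\[
H(t)=\int_0^{\lambda t}S^{2R}_r\one_{B'}\,dr .
\]
Then $0\leq H\leq R$ and $\cP H=(\lambda\rho-1)S^{2R}_{\lambda t}\one_{B'}+\one_{B'}$, which is nonpositive outside $B'$. Comparison on $B_{2R}\setminus B'$ gives $u\geq cH/R$. Finally, $H(T)$ is bounded below on $B_R$ by Lemma \ref{dir}.
\end{proof}

We conclude with the covering argument of Krylov and Safonov \cite{KS}.

\begin{proof}[Proof of Theorem \ref{ks}]
Let $K_0=(0,1)^{1+d}$. We claim that there are $R_0$ and $c>0$ such that every solution $u\geq0$ in $(0,3]\times B_{R_0}$ satisfies
\begin{equation}\label{growth}
|\{u\geq1\}\cap K_0|\geq\tfrac12\quad\Longrightarrow\quad u\geq c\ \text{ on }[2,3]\times B_1 .
\end{equation}
If $0\leq u\leq2$, then \eqref{growth} applies to $u$ or to $2-u$, and reduces the oscillation by a fixed factor. The class is invariant under translations and parabolic dilations, so (P1) follows by iteration.

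To prove \eqref{growth}, divide $K_0$ into dyadic boxes of spatial side $\ell=2^{-k}$ and height $\ell^2$. Choose $m\geq1$, $\eta>0$ and $\ell_0\in(0,1]$ such that
\[
\frac{m}{(m+1)(1-\ep_0)}=1+4\eta,\qquad 4m\ell_0^2\leq\eta .
\]
If a box $K\neq K_0$ has parent $\widehat K=(t-4\ell^2,t)\times I$, we put $K^*=(t,t+4m\ell^2)\times I$. Call $K$ \emph{full} for a set $A$ if $|A\cap K|>(1-\ep_0)|K|$. For $R_0$ large, Lemmas \ref{dens} and \ref{spread} give $c_*\in(0,1)$ such that, for every $b>0$ and every box $K$ that is full for $\{u\geq b\}$:
\begin{enumerate}[(a)]
\item if $\ell\geq\ell_0$, then $u\geq c_*b$ on $[2,3]\times B_1$;
\item if $\ell<\ell_0$, then $u\geq c_*b$ on $K^*\cap K_0$.
\end{enumerate}

Let $A_j=\{u\geq c_*^j\}\cap K_0$, and suppose that no box with $\ell\geq\ell_0$ is full for $A_j$. The maximal full boxes $K$ cover $A_j$ up to a null set, and their parents are not full. Keeping only the maximal parents, which are disjoint, we get $|A_j|\leq(1-\ep_0)|\bigcup\widehat K|$.

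Fix $x$, and let $(t_1,t_2)$ be a component of the section of $\bigcup K^*$ at $x$. The corresponding sections of the boxes $\widehat K$ lie in $(t_1-\frac{t_2-t_1}m,t_2)$. Hence $|\bigcup\widehat K|\leq\frac{m+1}m|\bigcup K^*|$. Moreover, $|\bigcup K^*\setminus K_0|\leq4m\ell_0^2$. By (b),
\[
|A_{j+1}|\geq(1+4\eta)|A_j|-\eta\geq|A_j|+\eta .
\]
This can happen at most $1/\eta$ times. So (a) applies with $b=c_*^j$ for some $j\leq1/\eta$, which proves \eqref{growth}.
\end{proof}

We shall also need the following lower bound. Let $D_r=[0,r^2]\times\overline{B_r}$.

\begin{lemma}\label{pos}
Suppose that $a$ or $\rho$ is independent of $t$, and let $r\leq\frac12$. Then $\cG\one_{D_r}\geq c(r)>0$ on $[1,4]\times B_2$.
\end{lemma}

\begin{proof}
If $\rho$ is independent of $t$, use Theorem \ref{classic}. In the other case $\cP(\lambda th_r)\leq1$, so that $\cG\one_{D_r}\geq\lambda th_r$ on $D_r$. Now use \eqref{bar}, and apply Lemma \ref{spread} from time $r^2$.
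\end{proof}

\section{H\"older continuity and the Harnack inequality}\label{s4}

From now on we fix $\theta\in[0,\frac12]$, and constants may also depend on $\theta$.

\begin{hyp}
$[\rho]_{\frac12-\theta}+[a]_\theta\leq M$.
\end{hyp}

For $\theta=0$ there is no condition on $a$, and for $\theta=\frac12$ there is none on $\rho$.

\begin{theorem}\label{main}
For every $\theta\in[0,\frac12]$ and $M\geq0$, the class of admissible pairs satisfying \textup{(H)} has properties \textup{(P1)} and \textup{(P2)}.
\end{theorem}

We say that a pair is \emph{$\ep$-flat} if (H) holds with $M=\ep$. The substitution $(t,x)\mapsto(t_0+r^2t,x_0+rx)$ multiplies $[f]_s$ by $r^{2s}$. Let $\sigma$ be the smallest positive element of $\{2\theta,1-2\theta\}$. Then
\begin{equation}\label{zoom}
\text{rescaling by }r\leq1\text{ turns an $\ep$-flat pair into an $\ep r^\sigma$-flat pair.}
\end{equation}

\subsection{Freezing the coefficients}

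We freeze only the coefficients that are constrained by (H):
\[
\rho_0=\begin{cases}\rho(0,x),&\theta<\frac12,\\ \rho(t,x),&\theta=\frac12,\end{cases}
\qquad
a_0=\begin{cases}a(0,x),&\theta>0,\\ a(t,x),&\theta=0.\end{cases}
\]
The frozen pair $(\rho_0,a_0)$ is $0$-flat. It satisfies (P1) by Theorem \ref{classic} or Theorem \ref{ks}. Let $\cG_0$ be its solution operator.

\begin{proposition}\label{green}
There are $\ep_1,\nu\in(0,1)$ with the following property. If the pair is $\ep$-flat with $\ep\leq\ep_1$, and $\varphi(x)$ is Lipschitz with $|\nabla\varphi|\leq\nu$, then for all bounded $f$,
\[
\|e^\varphi\cG f\|_{L^2(\Sigma)}\leq C\|e^\varphi f\|_{L^2(\Sigma)},\qquad
\|e^\varphi(\cG-\cG_0)f\|_{L^2(\Sigma)}\leq C\ep\|e^\varphi f\|_{L^2(\Sigma)} .
\]
The same estimates hold for the adjoints $\cG^*$ and $\cG_0^*$.
\end{proposition}

\begin{proof}
It suffices to treat $\cG$, bounded $\varphi$ and $f\in C_c^\infty(\Sigma)$. The rest follows by duality, approximation and Fatou's lemma.

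Let $\pi:\R\to\R$ be smooth and $1$-Lipschitz, equal to the identity on $[-5,5]$, and locally constant outside $[-6,6]$. We replace $t$ by $\pi(t)$ in all coefficients. This changes nothing on $\Sigma$ and does not increase the moduli of continuity. By \eqref{om}, we now have
\begin{equation}\label{close}
\|\rho-\rho_0\|_{(\frac12-\theta)}+\|a-a_0\|_{(\theta)}\leq C\ep .
\end{equation}
Let $D=\partial_t+1$. By Lemma \ref{mult}, the form
\[
\cA^\varphi(u,v)=\langle\rho Du,v\rangle+\big\langle a(\nabla u-u\nabla\varphi),\nabla v+v\nabla\varphi\big\rangle
\]
is bounded on $E_\theta\times E_{-\theta}$. We regard it as an operator from $E_\theta$ to $E_{-\theta}^*$, and define $\cA_0^\varphi$ in the same way from the frozen pair. Lemma \ref{mult} and \eqref{close} give
\begin{equation}\label{pert}
\|\cA^\varphi-\cA_0^\varphi\|\leq C\ep,\qquad \|\cA_0^\varphi-\cA_0^0\|\leq C\nu .
\end{equation}

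We claim that $\cA_0^0$ is invertible, with inverse bounded by a constant. By the Lax--Milgram lemma, it is enough to find a fixed isomorphism $J:E_\theta\to E_{-\theta}$ such that $\cA_0^0(u,Ju)\geq c\|u\|^2_{E_\theta}$. Let $\delta=\lambda^2/2$, and let a hat denote the unitary Fourier transform in $t$.

If $\theta<\frac12$, we follow \cite{Kaplan} and let $J$ have symbol $(1+|\tau|)^{2\theta}(1+i\delta\operatorname{sgn}\tau)$. Put $w=\Lambda^\theta u$. Both $\rho_0$ and $a_0$ commute with $\Lambda^\theta$, and $\rho_0$ is independent of $t$. Hence
\[
\cA_0^0(u,Ju)\geq\iint\rho_0(1+\delta|\tau|)|\widehat w|^2\,d\tau dx+\Big(\lambda-\frac\delta\lambda\Big)\|\nabla w\|_{L^2}^2 .
\]
If $\theta=\frac12$, the two coefficients exchange their roles. Let $J$ have symbol $1+i\tau+\delta|\tau|$. Then $\|Ju-Du\|_{L^2}\leq\delta\|Du\|_{L^2}$. Since $a_0$ is symmetric and independent of $t$,
\[
\cA_0^0(u,Ju)\geq\Big(\lambda-\frac\delta\lambda\Big)\|Du\|_{L^2}^2+\lambda\iint(1+\delta|\tau|)|\nabla\widehat u|^2\,d\tau dx .
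\]
This proves the claim. By \eqref{pert}, if $\ep_1$ and $\nu$ are small, then $\cA^\varphi$ and $\cA_0^\varphi$ have bounded inverses, which differ by at most $C\ep$.

Let $u$ be the bounded solution of $\cP u=f$ on $\R^{1+d}$ that vanishes for $t\leq-5$. The coefficients are independent of $t$ for $t\geq6$, so $u$ and $\partial_tu$ remain bounded in $H^1(\R^d)$. Therefore $e^{\varphi-t}u\in E_\theta$ and $\cA^\varphi(e^{\varphi-t}u)=e^{\varphi-t}f$. The same holds for the frozen pair. Since $E_\theta\subset L^2\subset E_{-\theta}^*$, the proposition follows by restriction to $\Sigma$.
\end{proof}

\subsection{Solutions in a strip}

We pass from $L^2$ to pointwise estimates by a weighted form of Campanato's iteration \cite{Camp}. Define
\[
\cN(u,r)^2=r^{-d-2}\int_{-r^2}^0\int_{\R^d}e^{-2\nu|x|/r}u(t,x)^2\,dxdt .
\]
This is the $L^2$ norm for a measure whose mass does not depend on $r$. For $\kappa\leq1$, it satisfies $\cN(u,\kappa r)\leq\kappa^{-(d+2)/2}\cN(u,r)$.

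\begin{proposition}\label{camp}
There is $\gamma\in(0,1)$ such that, for every $\ep_1$-flat pair and every bounded solution $u$ in $(-1,0]\times\R^d$,
\[
|u(0,0)|\leq C\cN(u,1),\qquad \cN\big(u-u(0,0),r\big)\leq Cr^\gamma\cN(u,1),\quad r\leq1 .
\]
If $\theta<\frac12$, the same holds, with time reversed, for bounded solutions of \eqref{adj}.
\end{proposition}

\begin{proof}
Suppose first that the pair is $\ep$-flat with $\ep\leq\ep_1$. Let $\chi(t)$ be smooth, equal to $0$ for $t\leq-1$ and to $1$ for $t\geq-\frac12$, and let $f=\rho\chi'u$. Then $\chi u=\cG f$ for $t\leq0$, while $w=\cG_0f$ solves the frozen equation for $t>-\frac12$. By Proposition \ref{green},
\[
\|e^{-\nu|x|}(u-w)\|_{L^2((-\frac12,0)\times\R^d)}\leq C\ep\,\cN(u,1).
\]
Let $k\in\R$ and $A=\cN(u-k,1)+\ep\,\cN(u,1)$. By \eqref{locbd} for the frozen pair, $|w-k|\leq CAe^{\nu|x|}$ for $-\frac14<t\leq0$. If $\gamma_0$ is the exponent in (P1) for frozen pairs, it follows that, for these $t$,
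\[
|w(t,x)-w(0,0)|\leq CA\,(|x|+|t|^{1/2})^{\gamma_0}e^{\nu|x|}.
\]
Thus, for $\kappa\leq\frac12$,
\begin{equation}\label{step}
\cN\big(u-w(0,0),\kappa\big)\leq C_1\kappa^{\gamma_0}\cN(u-k,1)+C\kappa^{-(d+2)/2}\ep\,\cN(u,1).
\end{equation}

Fix $\kappa$ with $C_1\kappa^{\gamma_0}\leq\frac12$. Let $n_j=\cN(u,\kappa^j)$ and $e_j=\min_k\cN(u-k,\kappa^j)$, and let $k_j$ be the minimizer. By \eqref{zoom} and \eqref{step},
\begin{equation}\label{rec}
e_{j+1}\leq\tfrac12e_j+C\kappa^{j\sigma}n_j .
\end{equation}
Moreover, $|k_0|\leq Cn_0$ and $|k_{j+1}-k_j|\leq Ce_j$. Summing \eqref{rec}, we obtain
\[
n_j\leq Cn_0+C\sum_{i\leq j}e_i\leq Cn_0+C\sum_{i<j}\kappa^{i\sigma}n_i .
\]
The discrete Gronwall lemma gives $n_j\leq Cn_0$. Then \eqref{rec} gives $e_j\leq C\kappa^{j\gamma}n_0$ for some $\gamma\in(0,1)$. Since $u$ is bounded and continuous, $k_j\to u(0,0)$. Hence $|k_j-u(0,0)|\leq C\kappa^{j\gamma}n_0$, and both estimates follow.

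If $\theta<\frac12$, then $\rho_0$ is independent of $t$. After time reversal, the frozen adjoint equation is therefore covered by Theorem \ref{classic}. We subtracted constants only from solutions of the frozen equation, so the proof applies with $\cG^*$ in place of $\cG$.
\end{proof}

We record two consequences for $\ep_1$-flat pairs. Let $u$ be a bounded solution in $(t-R^2,t]\times\R^d$, where $R\leq1$. Then, for $z=(t,x)$ and $r\leq R$,
\begin{equation}\label{ghol}
\osc_{Q_r(z)}u\leq C(r/R)^\gamma\|u\|_\infty .
\end{equation}
Indeed, we may assume that $r\leq R/4$. If $z'\in Q_r(z)$, then $Q_r(z')\subset Q_{2r}(z)$. Proposition \ref{camp}, rescaled by $R/2$, compares both $u(z)$ and $u(z')$ with the mean of $u$ on $Q_r(z')$.

Next, let $|f|\leq1$, $t\in[0,4]$ and $r\leq1$. Split $f$ at time $t-r$. We apply \eqref{triv} to the later part, and \eqref{ghol} with $R=\sqrt r$ to the earlier part. This gives
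\begin{equation}\label{equi}
\osc_{Q_r(z)}\cG f+\osc_{Q_r(z)}\cG_0f\leq Cr^{\gamma/2}.
\end{equation}

\subsection{Local solutions}

The next lemma shows that distant lateral data have little influence.

\begin{lemma}\label{exit}
For every $\eta\in(0,1)$ there is $K=K(\eta)\geq2$ such that the following holds for all $\ep_1$-flat pairs. If $T\leq4$, $v\leq1$ is a subsolution in $(0,T]\times B_K$, and $v(0,\cdot)\leq0$, then $v\leq\eta$ on $[0,T]\times B_2$.
\end{lemma}

\begin{proof}
Let $|f|\leq1$, and suppose that $f$ vanishes on $(-5,5)\times B_R(x)$. By \eqref{equi} and Proposition \ref{green} with $\varphi=-\nu|\cdot-x|$,
\[
|\cG f(t,x)|\leq C\inf_{r\leq1}\big(r^{\gamma/2}+r^{-(d+2)/2}e^{-\nu R/2}\big),\qquad t\in[0,4].
\]
The right-hand side tends to $0$ as $R\to\infty$. By \eqref{triv},
\[
V:=\cG(\rho\one_{\{|x|>K/2\}})=t+5-\cG(\rho\one_{\{|x|\leq K/2\}}).
\]
So, for $K$ large and $t\in[0,4]$, we have $V\leq\eta$ on $B_2$ and $V\geq1$ on $\partial B_K$. Since $V$ is a nonnegative supersolution, $v\leq V$.
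\end{proof}

\begin{lemma}\label{expand}
There are $\ep_2\in(0,\ep_1]$, $K_1\geq2$ and $c_1\in(0,1)$ such that the following holds for all $\ep_2$-flat pairs. If $1\leq T\leq4$, $u\geq0$ solves \eqref{eq} in $(0,T]\times B_{K_1}$, and $u(0,\cdot)\geq1$ on $B_1$, then $u(T,\cdot)\geq c_1$ on $B_2$.
\end{lemma}

\begin{proof}
Fix $r_1\leq1/K(\frac12)$ with $r_1^2\leq\lambda/4$. Lemma \ref{exit}, rescaled by $r_1$ and applied to $1-u$, gives $u\geq\frac12$ on $D_{r_1}$. Let $f=\one_{D_{r_1}}$. Then $0\leq\cG f\leq\frac14$ by \eqref{triv}. By Lemma \ref{pos}, $\cG_0f\geq3c_1$ on $[1,4]\times B_2$ for some $c_1\in(0,1)$. On the same set, \eqref{equi} and Proposition \ref{green} give
\[
|\cG f-\cG_0f|\leq C\inf_{r\leq1}\big(r^{\gamma/2}+r^{-(d+2)/2}\ep_2\big)\leq c_1,
\]
provided that $\ep_2$ is small.

The function $v=(\cG f-u)_+$ vanishes near $D_{r_1}$, so it is a subsolution. It is at most $1$ and vanishes at time $0$. With $K_1=K(c_1)$, Lemma \ref{exit} yields $u(T,\cdot)\geq\cG f(T,\cdot)-c_1\geq c_1$ on $B_2$.
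\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_0\in(0,1]$ with $Mr_0^\sigma\leq\ep_2$. By \eqref{zoom}, the preceding results are available at every point and at every scale $r\leq r_0$.

(P1). Consider an $\ep_1$-flat pair and a solution $0\leq u\leq1$ in $(0,1]\times B_K$, where $K=K(\frac18)$. Extend $u(0,\cdot)$ to a continuous function from $\R^d$ to $[0,1]$, and let $U$ be the bounded solution with this initial value. By Lemma \ref{exit}, $|u-U|\leq\frac18$ on $[0,1]\times B_2$. By \eqref{ghol}, the oscillation of $U$ on $Q_\kappa(1,0)$ is at most $\frac14$ for a small constant $\kappa$. Returning to the original pair, we get
\[
\osc_{Q_{\kappa r}(z)}u\leq\tfrac12\osc_{Q_{Kr}(z)}u,\qquad r\leq r_0,
\]
for all solutions in $Q_{Kr}(z)$. Iteration gives (P1).

(P2). Let $u\geq0$ solve \eqref{eq} in $Q_{4R}(t,x)$, and let $A$ be its supremum on $Q_R(t-2R^2,x)$. Choose $N\geq1$ with $2^{-N}\leq c_1$, and let $\eta=r_0/(100K_1)$. We apply Lemma \ref{pick} in $Q_{2R}(t-2R^2,x)$. It gives a point $(t',x')$ and a radius $r\leq2\eta R$ such that $u(t',\cdot)\geq c(R/r)^NA$ on $B_r(x')$.

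Now apply Lemma \ref{expand} with $T=1$ at the scales $r,2r,4r,\dots$, until the radius of the ball reaches a value $r_*\in(\eta R,2\eta R]$. This takes time at most $r_*^2$, and multiplies the lower bound by at least $(r/r_*)^N$. Hence $u(t'',\cdot)\geq cA$ on $B_{r_*}(x')$ for some $t''\in[t',t'+r_*^2]$.

Let $(s,y)\in Q_R(t,x)$. Then $R^2/2\leq s-t''\leq6R^2$ and $|y-x'|\leq3R$. Divide the segment from $(t'',x')$ to $(s,y)$ into $n=\lfloor(s-t'')/r_*^2\rfloor\leq6\eta^{-2}$ equal parts. Each part has duration in $[r_*^2,2r_*^2]$ and spatial length at most $r_*$. So $n$ further applications of Lemma \ref{expand} give $u(s,y)\geq c\,c_1^nA$.
\end{proof}

\section{Gaussian bounds}\label{s5}

In this section we use the part of Proposition \ref{camp} that concerns the adjoint equation.

\begin{theorem}\label{gauss}
For every $\theta\in[0,\frac12)$ and $M\geq0$, the class of admissible pairs satisfying \textup{(H)} has property \textup{(P3)}.
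\end{theorem}

\begin{proof}
It suffices to treat $\ep$-flat pairs for one small $\ep>0$. Indeed, \eqref{zoom} then gives the bounds for $\tau\leq\tau_0(M)$, and the Chapman--Kolmogorov equation extends them to $\tau\leq1$.

\emph{Upper bound.} Let $f$ be bounded and supported in $(0,1)\times\R^d$. Propositions \ref{camp} and \ref{green} give $|\cG f(3,x)|\leq C\|e^{-\nu|\cdot-x|}f\|_{L^2}$. By duality,
\[
\int_0^1\int_{\R^d}e^{2\nu|y-x|}\Gamma(3,x;s,y)^2\,dyds\leq C .
\]
Proposition \ref{camp} for \eqref{adj}, at the point $(0,y)$, now gives $\Gamma(3,x;0,y)\leq Ce^{-\nu|x-y|}$. By \eqref{zoom},
\begin{equation}\label{expo}
\Gamma(t,x;s,y)\leq C\tau^{-d/2}e^{-\nu|x-y|/\sqrt\tau},\qquad \tau=t-s\leq3 .
\end{equation}

To improve the decay, we use exponential weights as in Davies \cite{Davies}. Let $\zeta\in\R^d$, and divide $[s,t]$ into $n=1+\lfloor4|\zeta|^2\tau/\nu^2\rfloor$ equal intervals. On each of them, by \eqref{expo}, the kernel $e^{\zeta\cdot(x-y)}\Gamma$ is at most $C(n/\tau)^{d/2}$, and its integral in $y$ is at most $C$. Composing these kernels, we get
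\[
e^{\zeta\cdot(x-y)}\Gamma(t,x;s,y)\leq C^n(n/\tau)^{d/2}\leq C_2\tau^{-d/2}e^{C_2|\zeta|^2\tau}.
\]
The choice $\zeta=(x-y)/(2C_2\tau)$ proves the upper bound.

\emph{Lower bound.} Let $f=\one_{[1,2]\times B_1}$. By Theorem \ref{classic}, $\cG_0^*f(0,0)\geq c$. Propositions \ref{camp} and \ref{green}, applied to the adjoints, give
\[
|\cG^*f(0,0)-\cG_0^*f(0,0)|\leq C\inf_{r\leq1}\big(r^\gamma+r^{-(d+2)/2}\ep\big)\leq c/2
\]
for $\ep$ small. Hence $\Gamma(\cdot\,;0,0)$ exceeds a positive constant at some point of $[1,2]\times B_1$. A bounded number of applications of (P2) gives $\Gamma(3,x;0,0)\geq c'$ for $|x|\leq3$. By \eqref{zoom},
\[
\Gamma(t,x;s,y)\geq c\,\tau^{-d/2}\qquad\text{if }|x-y|^2\leq\tau\leq3 .
\]
For general $x,y$ we use the usual chain (see \cite{FS}). Divide the segment from $(s,y)$ to $(t,x)$ into $n=1+\lfloor9|x-y|^2/\tau\rfloor$ equal parts. In the Chapman--Kolmogorov equation, integrate only over the balls of radius $\frac13\sqrt{\tau/n}$ around the division points. This gives $\Gamma\geq c^n\tau^{-d/2}$, as required.
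\end{proof}

\begin{remark}
The value $\theta=\frac12$ has to be excluded. Fabes and Kenig \cite{FK} constructed equations $\rho\,\partial_tu=\partial_x^2u$ with continuous $\rho$ whose transition probabilities are singular.
\end{remark}

\section{Sharpness of the conditions}\label{s6}

The counterexamples of \cite{CS} and \cite{HK} use oscillating coefficients that create a drift. Here we estimate this drift when many scales are present, which is needed to reach the borderline cases.

\subsection{The effective drift}

Let $d=1$ and $\T^2=(\R/2\pi\mathbb Z)^2$, and let $\langle\cdot\rangle$ denote the mean over $\T^2$. Let $\cK$ act as $(\partial_t-\partial_x^2)^{-1}$ on nonconstant Fourier modes and as zero on constants. From its symbol,
\begin{equation}\label{heat}
\|\cK(f+\partial_xg)\|_{E_\theta}\leq C\big(\|f\|_{\theta-1/2}+\|g\|_\theta\big).
\end{equation}
Put $\cT=-\partial_t\cK\partial_x$. For smooth functions $p,q$ on $\T^2$, we write
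\[
\ep_p=\|p\|_{(\frac12-\theta)},\qquad\ep_q=\|q\|_{(\theta)},\qquad p^\ell(t,x)=p(t/\ell^2,x/\ell).
\]
By Lemma \ref{mult} and \eqref{heat},
\begin{equation}\label{bil}
|\langle p\,\cT q\rangle|\leq C\ep_p\ep_q .
\end{equation}

\begin{lemma}\label{cell}
There is $\delta_0>0$ such that, if $\ep_p,\ep_q\leq\delta_0$, then $(1+p,1+q)$ is admissible and $\ep_1$-flat, and the corresponding equation has a solution $\phi=x+bt+\psi(t,x)$. Here $\psi$ is smooth and periodic, $|b|+\|\psi\|_{L^2}\leq1$, and
\begin{equation}\label{drift}
|b-\langle p\,\cT q\rangle|\leq C\ep_p\ep_q(\ep_p+\ep_q).
\end{equation}
\end{lemma}

\begin{proof}
For $\psi\in E_\theta$, let $b(\psi)=-\langle p\,\partial_t\psi\rangle/\langle1+p\rangle$. Consider the equation
\begin{equation}\label{fix}
\psi=\cK\big[\partial_xq+\partial_x(q\,\partial_x\psi)-p\,(\partial_t\psi+b(\psi))\big].
\end{equation}
By Lemma \ref{mult} and \eqref{heat}, $|b(\psi)|\leq C\ep_p\|\psi\|_{E_\theta}$, and the linear part of the right-hand side has norm at most $C(\ep_p+\ep_q)$ on $E_\theta$. So, for small $\delta_0$, there is a solution with
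\[
\|\psi\|_{E_\theta}\leq C\ep_q,\qquad\|\psi-\cK\partial_xq\|_{E_\theta}\leq C\ep_q(\ep_p+\ep_q).
\]
These bounds give \eqref{drift} for $b=b(\psi)$. The bracket in \eqref{fix} has mean $b$. Applying $\partial_t-\partial_x^2$, we therefore obtain
\[
(1+p)(b+\partial_t\psi)=\partial_x\big((1+q)(1+\partial_x\psi)\big).
\]
The coefficients are smooth, and hence so is $\psi$.
\end{proof}

\begin{proposition}\label{fail}
Consider a sequence of pairs $(1+p^\ell,1+q^\ell)$, where $p,q$ are as in Lemma \ref{cell} and $\ell\leq1$. If $|b|/\ell\to\infty$ along the sequence, then it has none of the properties \textup{(P1)--(P3)}.
\end{proposition}

\begin{proof}
We first consider the pair $(1+p,1+q)$. Theorem \ref{main} and \eqref{locbd}, applied to $\phi$, give $|\psi|\leq C$. Let $K=K(\frac12)$ and $0<t-s\leq1$. We apply Lemma \ref{exit} repeatedly to the solution with datum $\one_{\{|y-x|>nK\}}$ at time $s$. Each time the radius decreases by $K$, the supremum is at least halved. Thus
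\[
\mu^s_{t,x}(|y-x|>nK)\leq2^{1-n}.
\]
Consequently, the quantity
\[
V(t,x;s)=\int\big(\phi(s,y)-\phi(t,x)\big)^2\mu^s_{t,x}(dy)
\]
is bounded by a constant when $t-s\leq1$. Since $\phi$ is a solution of linear growth, $V$ is a variance. The Chapman--Kolmogorov equation therefore gives
\[
V(t,x;s)=V(t,x;r)+\int V(r,y;s)\,\mu^r_{t,x}(dy),\qquad s<r<t .
\]
Hence $V(t,x;s)\leq C(1+t-s)$ for all $s<t$.

Now we pass to the rescaled pair, and put $B=b/\ell$. After a reflection, we may assume that $B>0$. The last bound and $|\psi|\leq C$ give
\begin{equation}\label{conc}
\int|y-x-Bt|^2\mu^0_{t,x}(dy)\leq C(\ell^2+t).
\end{equation}
Let $u(t,x)=\mu^0_{t,x}((B,\infty))$. This is a solution for $t>0$, with values in $[0,1]$. By \eqref{conc} and Chebyshev's inequality, as $B\to\infty$, $u(t,0)$ tends to $0$ for $t<1$ and to $1$ for $t>1$. So $u$ violates (P1), and $1-u$ violates (P2) with $R=\frac14$ and $t=1+\frac32R^2$. Also $\mu^0_{1,0}([-B/2,B/2])\to0$, which contradicts each of the two bounds in (P3).
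\end{proof}

\subsection{The exact thresholds}

Our coefficients are built from finite sums $F=\sum_{j\geq1}c_j\cos\xi_j$, where $\xi_j=2^jx+4^jt$. We have
\begin{equation}\label{lac}
\omega_F(h)\leq\sum_j|c_j|\min\{2,4^jh\},\qquad
\|F\|_{(s)}\leq C_s\Big(\sum_j4^{2js}c_j^2\Big)^{1/2}
\end{equation}
for $0<s<1$. The second bound follows from the first one at $h=4^{-i}$ and Young's convolution inequality. From the symbol of $\cT$,
\begin{equation}\label{symb}
\cT\cos\xi_j=\frac{2^j}{\sqrt2}\cos\Big(\xi_j-\frac\pi4\Big),\qquad
\cT^*\cos\xi_j=\frac{2^j}{\sqrt2}\cos\Big(\xi_j+\frac\pi4\Big).
\end{equation}
In particular, $\langle\cos\xi_i\,\cT\cos\xi_j\rangle$ equals $2^j/4$ if $i=j$, and $0$ otherwise.

By a \emph{modulus} we mean a concave nondecreasing function $\omega$ on $[0,1]$ with $\omega(0)=0<\omega(1)$. Inequalities between moduli are understood on $[0,1]$.

\begin{lemma}\label{select}
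Let $s\in\{\frac14,\frac12\}$, and let $\omega$ be a modulus with $\int_0^1\omega(h)^2h^{-1-2s}dh=\infty$. For every $A>0$ and $\ell=2^{-n}$, $n\geq1$, there is a sum $F$ as above such that
\[
\omega_{F^\ell}\leq\omega,\qquad\sum_j4^{2js}c_j^2=\ell^{4s}A^2 .
\]
\end{lemma}

\begin{proof}
For $j\geq0$, let $w_j=\min\{\omega(4^{-j}),4^{-js}\}$ and $m_j=4^{js}w_j\in(0,1]$. Then $\sum m_j^2=\infty$, $w_j$ is nonincreasing, and $4^jw_j$ is nondecreasing. Define
\[
I=\{j:\ m_i\leq4^{|i-j|/8}m_j\text{ for all }i\geq0\}.
\]
Given $i$, any index $j$ that maximizes $4^{-|i-j|/8}m_j$ belongs to $I$, by the triangle inequality, and satisfies $m_i\leq4^{-|i-j|/8}m_j$. Hence $\sum_{j\in I}m_j^2=\infty$.

Since $\frac18<\min\{s,1-s\}$, the definition of $I$ gives $\sum_{j\geq k}w_j\leq Cw_k$ and $\sum_{j\leq k}4^jw_j\leq C4^kw_k$ for $k\in I$. We apply these bounds to the elements of $I$ nearest to $i$ on each side, and use the monotonicity of the two sequences. This yields
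\[
\sum_{j\in I}w_j\min\{1,4^{j-i}\}\leq Cw_i,\qquad i\geq0 .
\]
By \eqref{lac} and concavity, there is $\eta>0$ such that $F=\eta\sum_{j\in I'}w_j\cos\xi_{j-n}$ satisfies $\omega_{F^\ell}\leq\omega$ for every finite $I'\subset I\cap(n,\infty)$. For this $F$ we have $\sum4^{2js}c_j^2=\eta^2\ell^{4s}\sum_{j\in I'}m_j^2$. Take $I'$ large enough, and multiply $F$ by a factor in $(0,1]$.
\end{proof}

We can now state the classification. The dimension $d\geq1$ is again arbitrary.

\begin{theorem}\label{sharp}
Let $\alpha,\beta\in[0,1]$, and let $\omega$ be a modulus.
\begin{enumerate}[(i)]
\item Consider the admissible pairs with $\omega_\rho(h)\leq h^\alpha$ and $\omega_a(h)\leq h^\beta$, where an exponent $0$ means no condition. Each of \textup{(P1)} and \textup{(P2)} holds if and only if $\alpha+\beta>\frac12$. If $\alpha>0$, the same is true of \textup{(P3)}.
\item For the admissible pairs with $\omega_\rho\leq\omega$, each of \textup{(P1)--(P3)} holds if and only if
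\[
\int_0^1\frac{\omega(h)^2}{h^2}\,dh<\infty .
\]
For the admissible pairs with $\omega_a\leq\omega$, the same condition is equivalent to each of \textup{(P1)} and \textup{(P2)}.
\item Consider the pairs \eqref{metric}, where $g$ is smooth with bounded derivatives, $\lambda I\leq g\leq\lambda^{-1}I$ and $\omega_g\leq\omega$. Each of \textup{(P1)--(P3)} holds if and only if
\[
\int_0^1\frac{\omega(h)^2}{h^{3/2}}\,dh<\infty .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Sufficiency follows from Theorems \ref{main} and \ref{gauss}. In (ii), take $\theta=0$ for the first class and $\theta=\frac12$ for the second. This also covers (i) when $\alpha\beta=0$. In the rest of (i), take $\theta\in(0,\frac12)$ with $\frac12-\alpha<\theta<\beta$. In (iii), take $\theta=\frac14$ and replace $\lambda$ by $\lambda^{1+d/2}$.

For necessity it is enough to treat $d=1$. In higher dimensions, we extend $a$, or $g$, by an identity block. Solutions depending on $(t,x_1)$ remain solutions, and the one-dimensional measure $\mu^s_{t,x}$ is the first marginal of the new one. By Proposition \ref{fail}, it remains to make $|b|/\ell$ arbitrarily large within each class.

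(ii) Let $F$ be given by Lemma \ref{select} with $s=\frac12$, so that $\|F\|_{(1/2)}\leq C\ell A$. For the first class, take
\[
\theta=0,\qquad p=F,\qquad G=\cT^*F,\qquad q=\delta G/\sqrt{G^2+\kappa}.
\]
For the second class, take
\[
\theta=\tfrac12,\qquad q=F,\qquad G=\cT F,\qquad p=\delta G/\sqrt{G^2+\kappa}.
\]
In both cases $\langle G^2\rangle=\ell^2A^2/4$ by \eqref{symb}. For each $t$, $G$ is a lacunary series in $x$ with frequencies $2^j$. The $L^1$ and $L^2$ norms of such series are comparable (see \cite[Chapter V, \S8]{Zyg}), so $\langle|G|\rangle\geq c\ell A$. For $\kappa>0$ small, $\langle p\,\cT q\rangle\geq\frac12\delta\langle|G|\rangle$. Then \eqref{drift} gives
\[
b/\ell\geq\delta A\big(c-C\delta-C\ell A\big).
\]
Fix $\delta$ small, then take $A$ large, and finally $\ell$ small.

(i) Increasing the exponents makes the class smaller, so we may assume that $\alpha+\beta=\frac12$. The case $\alpha\beta=0$ is (ii) with $\omega(h)=\sqrt h$. Otherwise, take $\theta=\beta$ and
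\[
p=\eta\,\ell^{2\alpha}\sum_{j=1}^N4^{-j\alpha}\cos\xi_j,\qquad
q=\eta\,\ell^{2\beta}\sum_{j=1}^N4^{-j\beta}\cos\xi_j .
\]
By \eqref{lac}, $p^\ell$ and $q^\ell$ satisfy the H\"older conditions for some $\eta>0$ independent of $N$ and $\ell$. Also $\ep_p\leq C\ell^{2\alpha}\sqrt N$ and $\ep_q\leq C\ell^{2\beta}\sqrt N$. By \eqref{symb}, $\langle p\,\cT q\rangle=\eta^2\ell N/4$. Thus \eqref{drift} shows that $b/\ell\to\eta^2N/4$ as $\ell\to0$, and $N$ is arbitrary.

(iii) Take $\theta=\frac14$, and apply Lemma \ref{select} to $\omega/3$ with $s=\frac14$. Then $\|F\|_{(1/4)}\leq C\ell^{1/2}A$, and for small $\ell$ the metric $g=(1+F^\ell)^2$ belongs to the class. It corresponds to
\[
p=F,\qquad q=-F+\frac{F^2}{1+F}.
\]
We have $\|q+F\|_{(1/4)}\leq C\ell A^2$, and $\langle F\,\cT F\rangle=\ell A^2/4$ by \eqref{symb}. So \eqref{bil} and \eqref{drift} give $b=-\ell A^2/4+O(\ell^{3/2}A^3)$. Hence $|b|/\ell\to A^2/4$ as $\ell\to0$, and $A$ is arbitrary.
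\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} M. Achache and E. M. Ouhabaz. Lions' maximal regularity problem with $H^{1/2}$-regularity in time. \emph{J. Differential Equations} 266 (2019).

\bibitem{ADLO} W. Arendt, D. Dier, H. Laasri and E. M. Ouhabaz. Maximal regularity for evolution equations governed by non-autonomous forms. \emph{Adv. Differential Equations} 19 (2014).

\bibitem{Aronson} D. G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968).

\bibitem{AE} P. Auscher and M. Egert. On non-autonomous maximal regularity for elliptic operators in divergence form. \emph{Arch. Math.} 107 (2016).

\bibitem{BDD} H. Bouton, L. Desvillettes and H. Dietert. Global strong solutions for the triangular Shigesada--Kawasaki--Teramoto cross-diffusion system in three dimensions and parabolic regularisation for increasing functions. Preprint (2025).

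\bibitem{Camp} S. Campanato. Equazioni paraboliche del secondo ordine e spazi $\mathcal L^{2,\theta}(\Omega,\delta)$. \emph{Ann. Mat. Pura Appl.} 73 (1966).

\bibitem{CS} G. Chen and M. Safonov. On second order elliptic and parabolic equations of mixed type. \emph{J. Funct. Anal.} 272 (2017).

\bibitem{Davies} E. B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109 (1987).

\bibitem{DHZ} A. Dembo, R. Huang and T. Zheng. Random walks among time increasing conductances: heat kernel estimates. \emph{Probab. Theory Related Fields} 175 (2019).

\bibitem{DZ} D. Dier and R. Zacher. Non-autonomous maximal regularity in Hilbert spaces. \emph{J. Evol. Equ.} 17 (2017).

\bibitem{FK} E. B. Fabes and C. E. Kenig. Examples of singular parabolic measures and singular transition probability densities. \emph{Duke Math. J.} 48 (1981).

\bibitem{FS} E. B. Fabes and D. W. Stroock. A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash. \emph{Arch. Rational Mech. Anal.} 96 (1986).

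\bibitem{Fackler} S. Fackler. J.-L. Lions' problem concerning maximal regularity of equations governed by non-autonomous forms. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017).

\bibitem{Friedman} A. Friedman. \emph{Partial Differential Equations of Parabolic Type}. Prentice-Hall, 1964.

\bibitem{HK} R. Huang and T. Kumagai. Stability and instability of Gaussian heat kernel estimates for random walks among time-dependent conductances. \emph{Electron. Commun. Probab.} 21 (2016).

\bibitem{Kaplan} S. Kaplan. Abstract boundary value problems for linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966).

\bibitem{KoSt} E. Kopfer and K.-T. Sturm. Heat flow on time-dependent metric measure spaces and super-Ricci flows. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{KS} N. V. Krylov and M. V. Safonov. A certain property of solutions of parabolic equations with measurable coefficients. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 44 (1980).

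\bibitem{Moser} J. Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.} 17 (1964).

\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80 (1958).

\bibitem{Par} F. Paronetto. A Harnack inequality for solutions of elliptic-parabolic equations. arXiv:2303.15357 (2023).

\bibitem{PS} M. Pierre and D. Schmitt. Blowup in reaction-diffusion systems with dissipation of mass. \emph{SIAM J. Math. Anal.} 28 (1997).

\bibitem{PE} F. O. Porper and S. D. Eidel'man. Two-sided estimates of fundamental solutions of second-order parabolic equations, and some applications. \emph{Russian Math. Surveys} 39 (1984).

\bibitem{Sturm} K.-T. Sturm. Analysis on local Dirichlet spaces III. The parabolic Harnack inequality. \emph{J. Math. Pures Appl.} 75 (1996).

\bibitem{Zyg} A. Zygmund. \emph{Trigonometric Series}, Vol. I, 2nd ed. Cambridge University Press, 1959.

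\end{thebibliography}

\end{document}
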